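\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbf C}
\newcommand{\rr}{\mathbf R}
\newcommand{\E}{\mathcal E_m}
\newcommand{\W}{\mathcal W}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[]{Gevrey regularity of proper holomorphic maps and CR maps without nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega,\Omega'$ be bounded domains in $\cc^n$ with boundaries of Gevrey class $G^s$. Let $F\colon\Omega\to\Omega'$ be a proper holomorphic map which is smooth up to the boundary. Then $F$ is of class $G^s$ up to the boundary. The domains need not be pseudoconvex or of finite type. The method applies to Denjoy--Carleman classes of moderate growth and to any CR codimension. It shows that a $\mathcal C^3$ CR diffeomorphism between compact, globally minimal, generic submanifolds of such a class belongs to the same class.
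\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $m=(m_j)$ be a logarithmically convex sequence with $1=m_0\leq m_1$ and with moderate growth, $m_{j+k}\leq C^{j+k}m_jm_k$. The Denjoy--Carleman class $\E$ consists of the functions which locally satisfy $\|D^jg\|\leq B^{j+1}j!\,m_j$ for some $B$. The choice $m_j=j!^{s-1}$ gives the Gevrey class $G^s$, $s\geq1$. Our first result is the following.

\begin{thm}\label{proper}
Let $\Omega,\Omega'$ be bounded domains in $\cc^n$, $n\geq2$, with boundaries of class $\E$. Let $F\colon\Omega\to\Omega'$ be a proper holomorphic map. If $F\in\mathcal C^\infty(\ov\Omega)$, then $F\in\E(\ov\Omega)$. It suffices that $F\in\mathcal C^3(\ov\Omega)$ when $\Omega'$ is pseudoconvex, or when $F$ is a diffeomorphism of the closures.
\end{thm}

Here $F\in\E(\ov\Omega)$ means that one constant $B$ serves on all of $\Omega$. The Levi forms are unrestricted, and the boundaries may contain complex curves or open Levi-flat pieces. The second result is in arbitrary codimension. A CR manifold is \emph{globally minimal} if it consists of one CR orbit.

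\begin{thm}\label{cr}
Let $M,M'$ be compact generic submanifolds of $\cc^n$ of class $\E$. Assume that $M$ is globally minimal. Then every CR diffeomorphism $M\to M'$ of class $\mathcal C^3$ is of class $\E$.
\end{thm}

Both theorems come from a local statement in section~\ref{sec5}. It says that a strictly plurisubharmonic function has no local maximum on the $\E$-singular support of the map.

For real analytic boundaries, the reflection principle of Lewy~\cite{Le} and Pinchuk~\cite{Pi} was carried to Levi-degenerate points by Baouendi--Jacobowitz--Treves~\cite{BJT}, Baouendi--Rothschild~\cite{BR} and Diederich--Forn{\ae}ss~\cite{DF88}. Theorem~\ref{proper} is known in that case, and a recent preprint of Edigarian~\cite{Ed} removes all boundary assumptions on $F$. For the other classes, the closest result known to us is due to F\"urd\"os~\cite{Fu}, who extended a theorem of Lamel~\cite{La}. He proved that a $\mathcal C^k$ CR map is ultradifferentiable near a minimal point at which it is $k$-nondegenerate. This nondegeneracy fails at some points of $|z_1|^2+|z_2|^4=1$, even for the identity map. The degenerate case remained open, and it is the subject of this paper.

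In the smooth category, Fefferman's theorem~\cite{Fe} was extended to weakly pseudoconvex domains through the Bergman projection. Bell--Catlin~\cite{BC} and Diederich--Forn{\ae}ss~\cite{DF82} showed that a proper holomorphic map between smoothly bounded pseudoconvex domains is smooth on $\ov\Omega$ if $\Omega$ satisfies Condition R, that is, if its Bergman projection preserves $\mathcal C^\infty(\ov\Omega)$. Projections are less useful in smaller classes: by Christ~\cite{Ch}, the Szeg\H o projection need not preserve analyticity. Theorem~\ref{proper} shows that the $\mathcal C^\infty$ condition is all that is needed.

\begin{cor}\label{condR}
Let $\Omega,\Omega'$ be bounded pseudoconvex domains in $\cc^n$, $n\geq2$, with boundaries of class $\E$. If $\Omega$ satisfies Condition R, then every proper holomorphic map $\Omega\to\Omega'$ is in $\E(\ov\Omega)$.
\end{cor}

This applies when $\Omega$ is convex~\cite{BS} or of finite type~\cite{Ca}.

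The proof has two parts. We first show that where the Levi form is at least $R$, the Lewy--Pinchuk reflection extends the map, up to a small error, to a distance \emph{proportional} to $R$. We then maximize a weighted norm of the $k$-th derivative of the map. At a maximum point the Levi form is a large multiple of the distance to the boundary, so the first part applies there. The use of reflection for non-analytic boundaries goes back to Nirenberg--Webster--Yang~\cite{NWY}. The plurisubharmonicity of Taylor coefficients is Hartogs' idea, and weights which grow with the number of derivatives are due to Kohn~\cite{Ko}.

We do not address the conjecture that all proper holomorphic maps between smoothly bounded domains extend smoothly. Our method also leaves the following questions.

\medskip
\noindent{\bf Problem A.} {\it Do Theorems~\ref{proper} and~\ref{cr} hold if moderate growth is weakened to $m_{j+1}\leq C^{j+1}m_j$?}

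\smallskip
\noindent{\bf Problem B.} {\it Which closed sets occur as $\E$-singular supports of local smooth CR diffeomorphisms between minimal hypersurfaces of class $\E$?}

\section{Taylor polynomials and derivatives on segments}\label{sec2}

This section contains two lemmas which relate $\E$ to approximation by polynomials. They are variants of Dyn'kin's description~\cite{Dy} of these classes; see also Thilliez~\cite{Th}. We use freely that $\E$ contains the real analytic functions, is closed under composition with uniform bounds, and satisfies the inverse function theorem (see~\cite{Fu}).

Put $\mu_j=m_j^{1/j}\geq1$. The sequence $\mu_j$ is nondecreasing, and $\mu_{2j}\leq2^q\mu_j$ for some $q\geq1$. Hence
\begin{equation}\label{mu}
\mu_j\leq(2j/s)^q\mu_s,\qquad j\geq s\geq1.
\end{equation}
We write $|g|_j(x)=\|D^jg(x)\|/j!$, with the operator norm of the multilinear map $D^jg(x)$. Thus $g\in\E$ if and only if locally $|g|_j\leq(B\mu_j)^j$ for $j\geq1$. For a holomorphic map $G$, the Cauchy inequalities and polarization give
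\begin{equation}\label{cauchy}
|G|_k(z)\leq(e/r)^k\sup_{B(z,r)}|G|.
\end{equation}

\begin{lemma}\label{taylor}
Let $g$ be of class $\E$ near a compact subset $S$ of a euclidean space. There is $C_0$ such that for each $\theta\in(0,1)$ the following holds with some $c>0$. Let $x\in S$, $k\geq4$ and $0<R\leq c/\mu_k$. Let $T$ be the Taylor polynomial of $g$ at $x$ of degree $k-1$. Then
\begin{itemize}
\item[(i)] the derivatives of $T$ of order at most $3$ are bounded by $C_0$ on the complex ball with center $x$ and radius $R$;
\item[(ii)] $|g-T|+\|Dg-DT\|\leq\theta^kR^2$ on the real ball with center $x$ and radius $R$.
\end{itemize}
\end{lemma}

\begin{proof}
For $3\leq j<k$, the homogeneous part of degree $j$ contributes to (i) at most
$$
j^3(C\mu_j)^jR^{j-3}\leq j^3(C\mu_j)^3(Cc)^{j-3}.
$$
By \eqref{mu}, $\mu_j$ has polynomial growth. So the sum over $j$ is bounded when $Cc\leq1/2$. The left side of (ii) is at most
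$$
2k(B\mu_k)^kR^{k-1}\leq2k(B\mu_k)^3(Bc)^{k-3}R^2.
$$
Since $k-3\geq k/4$, this gives (ii) for small $c$.
\end{proof}

The next lemma says that a fixed exponential gain over the Cauchy inequalities, at distances below $c/\mu_k$, implies $\E$ bounds. Set $K_0=16e^q$.

\begin{lemma}\label{segment}
Let $F$ be holomorphic near the segment $\{x+t\nu\colon0<t\leq t_0\}$, where $|\nu|=1$. Let $0<c\leq t_0$. Assume that for all $k\geq4$,
\begin{align}
|F|_k(x+t\nu)&\leq(C/t)^k,&&0<t\leq t_0,\label{seg1}\\
|F|_k(x+t\nu)&\leq C(K_0t)^{-k},&&0<t\leq c/\mu_k.\label{seg2}
\end{align}
Then $|F|_s\leq(B\mu_s)^s$ on the segment for all $s\geq4$. Here $B$ depends only on $C,c,q$.
\end{lemma}

\begin{proof}
Fix $s$ and $z=x+t\nu$. For $j\geq s$ put $d_j=c\,(s/2j)^q/\mu_s$. Then $d_j\leq c/\mu_j$ by \eqref{mu}. If $t>d_s$, the assertion follows from \eqref{seg1}.

Otherwise let $J\geq s$ satisfy $d_{J+1}<t\leq d_J$. Put $t_j=d_j$ for $s\leq j\leq J$, and $t_{J+1}=t$. Let $T_j$ be the Taylor polynomial of $F$ of degree $j-1$ at $z_j=x+t_j\nu$. With $Q_j=T_{j+1}-T_j$, we have
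$$
D^sF(z)=\sum_{j=s}^JD^sQ_j(z).
$$
At $z_{j+1}$, the derivatives of $Q_j$ and of $F-T_j$ agree up to order $j$. For $s\leq l<j$, Taylor's formula and \eqref{seg2} yield
\begin{align*}
|Q_j|_l(z_{j+1})&\leq\frac{C\,j!}{l!\,(j-l-1)!}\int_{t_{j+1}}^{t_j}\frac{(y-t_{j+1})^{j-l-1}}{(K_0y)^j}\,dy\\
&\leq C(4/K_0)^j\,t_{j+1}^{-l}.
\end{align*}
The last bound also holds for $l=j$, by \eqref{seg2}. Now $Q_j$ has degree at most $j$, and $|z-z_{j+1}|\leq t_{j+1}$. Therefore
$$
|Q_j|_s(z)\leq\sum_{l=s}^j\binom ls|Q_j|_l(z_{j+1})\,t_{j+1}^{l-s}\leq2C(8/K_0)^jd_{j+1}^{-s}.
$$
Since $((j+1)/s)^s\leq e^{j+1}$, we have $d_{j+1}^{-s}\leq(2^q\mu_s/c)^se^{q(j+1)}$. Hence $|Q_j|_s(z)\leq2Ce^q2^{-j}(2^q\mu_s/c)^s$. We sum over $j$.
\end{proof}

\section{Reflection at points with small Levi form}\label{sec3}

In this section we first fix a local setting. We then carry out the reflection, keeping track of the size of the Levi form. Finally we convert the result into bounds for derivatives.

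Let $M,M'$ be generic submanifolds of $\cc^n$ of class $\E$ and of the same codimension $d$, with $1\leq d<n$. Let $f\colon M\to M'$ be of class $\mathcal C^3$. Denote by $\Sigma$ the closed set of points of $M$ near which $f$ is not of class $\E$. Fix $p\in M$. Let $\rho,\rho'$ be $\rr^d$-valued defining functions of class $\E$ near $p,f(p)$, with $\pd\rho,\pd\rho'$ of rank $d$.

For a unit vector $y_0\in\rr^d$ and $0<\gamma<1$, put
$$
\sigma(y)=\frac{y\cdot y_0}{|y|}-\gamma,\qquad\Gamma=\{y\neq0\colon\sigma(y)>0\}.
$$
The cone $\Gamma$ is convex. On $\Gamma$ the function $D(y)=\dist(y,\rr^d\setminus\Gamma)$ is concave and homogeneous, and $D(y)\geq c\,\sigma(y)|y|$. A \emph{wedge} at $p$ is a set $\W=\{z\in V\colon\rho(z)\in\Gamma\}$, where $V$ is a neighborhood of $p$. When $d=1$, it is one side of $M$. On $\W$ we write
$$
\delta(z)=|\rho(z)|,\qquad\sigma(z)=\sigma(\rho(z)).
$$

We say that $f$ \emph{extends to a wedge} at $p$ if it is the boundary value of a holomorphic map $F$ on some $\W$, whose derivatives of order at most $3$ are bounded and continuous up to $M\cap V$. In real coordinates which include $\rho$, the set $\W\cup M$ is convex near $p$. So $F$ and its derivatives of order at most $2$ are Lipschitz there. On $M$ we have $d(\rho'\circ F)=a\,d\rho$ for a real $d\times d$ matrix $a$. We call $f$ \emph{transversal} at $p$ if $a(p)$ is invertible.

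We assume both properties for the rest of the section. All points lie in a fixed small neighborhood of $p$. The complex Hessian of a real function $u$ is denoted by $H_u(z;Y)=\sum u_{z_j\ov z_l}(z)Y_j\ov Y_l$.

\smallskip

Choose a parametrization $\phi\colon(\rr^n\times\rr^{n-d},0)\to(M,p)$ of class $\E$ such that $\pd_1\phi(0),\dots,\pd_n\phi(0)$ are independent over $\cc$. The map $v\mapsto d\rho_p(i\,d\phi_0(v,0))$ sends $\rr^n$ onto $\rr^d$. After a linear change in $\rr^n$, we may thus assume that
\begin{equation}\label{cone}
d\rho_p(i\pd_j\phi(0))\in\Gamma,\qquad1\leq j\leq n.
\end{equation}
For $x=\phi(u_0)$ and $u\in\rr^n$, put $\phi_x(u)=\phi(u_0+(u,0))$. Fix a unit vector $\nu$ for which $d\rho_p(\nu)$ is a positive multiple of $y_0$.

Let $\theta,k,R$ be as in Lemma~\ref{taylor}, applied to $\rho,\rho'$ and $\phi$. Put $\e=\theta^k$. For $x\in M$, let $P(z,\ov z)$, $P'(w,\ov w)$ and $E(u)$ be the Taylor polynomials of degree $k-1$ of $\rho$ at $x$, of $\rho'$ at $f(x)$, and of $\phi_x$ at $0$. Define
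$$
A(t)=E(t)+C_1\e R^2\nu,\qquad t\in\cc^n.
$$
We use the maximum norm for $t$. In the next two statements, the constants do not depend on $x,\theta,k,R$.

\begin{lemma}\label{chart}
There is $C_1$ such that the following hold for small $R$ and $|t|\leq R/n$.
\begin{itemize}
\item[(i)] $A$ is injective, and $A'$, $(A')^{-1}$, $A''$ are bounded. For real $u$ we have $|A(u)-\phi_x(u)|\leq C\e R^2$.
\item[(ii)] If $\IM t\in[0,\infty)^n$, then $A(t)\in\W$ and $D(\rho(A(t)))\geq c|\IM t|$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{taylor} and the choice of $\phi$. For real $u$, we have $\rho(\phi_x(u))=0$ and $|E(u)-\phi_x(u)|\leq\e R^2$. Hence $\rho(A(u))/(C_1\e R^2)$ is close to $d\rho_p(\nu)$ when $C_1$ is large, $R$ is small and $x$ is near $p$. So $\rho(A(u))\in\Gamma$. By \eqref{cone}, the derivatives $\pd_{v_j}\rho(A(u+iv))=d\rho(i\pd_jA)$ stay in a fixed compact convex subset of $\Gamma$. Integrating from $u$ to $u+iv$ gives (ii).
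\end{proof}

\begin{prop}\label{reflect}
There are positive constants $c_0,\e_0,R_0,C$ with the following property. Let $\e\leq\e_0$ and $R\leq R_0$. Suppose that for some unit vector $\xi\in\rr^d$,
\begin{equation}\label{levi}
H_{\xi\cdot\rho}(x;Y)\geq R|Y|^2,\qquad Y\in\ker\pd\rho(x).
\end{equation}
Then there is a holomorphic map $G$ on $\{|t|<c_0R\}$ such that
\begin{equation}\label{approx}
|G|\leq C,\qquad|G(u)-F(A(u))|\leq C\sqrt\e\quad\text{for real $u$}.
\end{equation}
\end{prop}

\begin{proof}
Put $r=c_1R$, where $c_1>0$ is small and will be fixed below. Until then, the constants $C$ do not depend on $c_1$. We take $\e_0\leq c_1^2$ and $R_0\leq c_1$, so that $\e R^2\leq r^2$. Let
$$
T=\{t\colon|t|\leq r,\ \IM t\in[0,\infty)^n\},\qquad g=F\circ A.
$$
By Lemma~\ref{chart}, $g$ is holomorphic near $T$.

\smallskip
\noindent{\it The equations.} We may assume that the last $d$ columns of $\pd\rho/\pd z$ are independent. For $\alpha\leq n-d$, let $L_\alpha=\pd_{z_\alpha}+\sum_{l>n-d}c_{\alpha l}\pd_{z_l}$ be the vector field with $L_\alpha\rho=0$. Its coefficients are rational functions of $\pd\rho/\pd z$. Replacing the latter by $\pd_zP(z,Z)$ gives a holomorphic vector $L^P_\alpha(z,Z)$. Put
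$$
X_\alpha(t)=F'(A(t))\,L^P_\alpha\bigl(A(t),\ov{A(\ov t)}\bigr).
$$
By transversality there is $\xi'\in\rr^d$ with $|\xi'|\leq C$ and $d(\xi'\cdot\rho'\circ F)=d(\xi\cdot\rho)$ at $x$. Define the $\cc^n$-valued map
$$
\Psi(t,W)=\Bigl(\bigl(\xi'\cdot\pd_wP'(g(t),W)X_\alpha(t)\bigr)_{\alpha\leq n-d},\ P'(g(t),W)\Bigr).
$$
We consider it for
$$
t\in T,\quad|W-\ell(t)|\leq r,\qquad\text{where }\ \ell(t)=\ov{g(0)}+\ov{g'(0)}\,t.
$$
On this set $(g(t),W)$ is within $Cr\leq R$ of $(f(x),\ov{f(x)})$. By Lemma~\ref{taylor}~(i) and the $\mathcal C^3$ bound of $F$, the derivatives of $\Psi$ of order at most $2$ are bounded by $C$.

The functions $\rho'\circ F$ and $L_\alpha(\rho'\circ F)$ are Lipschitz and vanish on $M$. So they are $O(\e R^2)$ at $A(u)$ when $u$ is real. With Lemma~\ref{taylor}~(ii), we get
\begin{equation}\label{resid}
|\Psi(u,\ov{g(u)})|\leq C\e R^2,\qquad u\in T\cap\rr^n.
\end{equation}
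Also $|\ov{g(u)}-\ell(u)|\leq Cr^2$. Hence the holomorphic map $t\mapsto\Psi(t,\ell(t))$ is $O(r^2)$ on $T\cap\rr^n$. Its second derivatives are bounded, so its first derivatives at $0$ are $O(r)$. Since $T$ is convex, Taylor's formula gives
\begin{equation}\label{resid2}
|\Psi(t,\ell(t))|\leq Cr^2,\qquad t\in T.
\end{equation}

\smallskip
\noindent{\it Solving for $W$.} We have $\|\pd_W\Psi-J\|\leq Cr$, where
$$
JW=\Bigl(\Bigl(\sum_{j,l}\xi'\cdot\rho'_{w_j\ov w_l}\,L_\alpha F_j(x)\,W_l\Bigr)_\alpha,\ \sum_l\rho'_{\ov w_l}W_l\Bigr)
$$
and the derivatives of $\rho'$ are taken at $f(x)$. The function $\xi'\cdot\rho'\circ F-\xi\cdot\rho$ vanishes on $M$ and has a critical point at $x$. So its real Hessian vanishes on $T_xM$, and its complex Hessian vanishes on $\ker\pd\rho(x)$. In the basis $\ov L_1,\dots,\ov L_{n-d},\pd_{\ov z_{n-d+1}},\dots,\pd_{\ov z_n}$, the chain rule therefore gives
$$
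J\,\ov{F'(x)}=\begin{pmatrix}\mathcal L&*\\0&a(x)\,(\rho_{\ov z_l})_{l>n-d}\end{pmatrix}.
$$
Here $\mathcal L$ is the matrix of $H_{\xi\cdot\rho}(x;\cdot)$ in the basis $L_\alpha$, and all entries are bounded. By \eqref{levi}, the inverse of this matrix has norm at most $C/R$. Thus $J$ is invertible and $\|J^{-1}\|\leq C/R$.

For $t\in T$, consider the map $W\mapsto W-J^{-1}\Psi(t,W)$ on the ball $|W-\ell(t)|\leq r$. Its Lipschitz constant is at most $Cr/R=Cc_1$. By \eqref{resid2}, it moves the center by at most $Cc_1r$. We now fix $c_1$ with $Cc_1\leq1/2$. The iterates of $\ell(t)$ converge uniformly to a solution $W(t)$ of $\Psi(t,W)=0$. It is continuous on $T$ and holomorphic in the interior. By \eqref{resid},
\begin{equation}\label{jump}
|W(u)-\ov{g(u)}|\leq2\,|J^{-1}\Psi(u,\ov{g(u)})|\leq C\e,\qquad u\in T\cap\rr^n.
\end{equation}

\smallskip
\noindent{\it Gluing the two sides.} Put $g^+=g$ on $T$, and $g^-(t)=\ov{W(\ov t)}$ on the conjugate set. We use the formula from Rudin's proof~\cite{Ru} of the edge-of-the-wedge theorem. For $|b|<1/2$ and $|\zeta|\leq1$, the quotient $(b+\zeta)/(1+b\zeta)$ has modulus less than $3$. Its imaginary part has the sign of
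$$
(1-|\zeta|^2)\IM b+(1-|b|^2)\IM\zeta.
$$
This is the sign of $\IM\zeta$ if $|\zeta|=1$ or if $b$ is real. For $|t|<r/6$, let $b_j=3t_j/r$, and let $\Theta(t,\zeta)$ have the components $\frac r3(b_j+\zeta)/(1+b_j\zeta)$. Then $\Theta(t,0)=t$. Define
$$
G(t)=\frac1{2\pi i}\int_{|\zeta|=1}g^\pm(\Theta(t,\zeta))\frac{d\zeta}\zeta,
$$
where $\pm$ is the sign of $\IM\zeta$. This map is bounded and holomorphic.

Let $u$ be real. The maps $g^\pm(\Theta(u,\cdot))$ are holomorphic on the two halves of the unit disc. By \eqref{jump}, they differ by at most $C\e$ on the diameter. Adding the Cauchy formulas for the two halves at the point $i\sqrt\e$, we obtain
$$
g(\Theta(u,i\sqrt\e))=\frac1{2\pi i}\int_{|\zeta|=1}\frac{g^\pm(\Theta(u,\zeta))}{\zeta-i\sqrt\e}\,d\zeta+O(\sqrt\e).
$$
The left side is $g(u)+O(\sqrt\e)$ and the right side is $G(u)+O(\sqrt\e)$. This proves \eqref{approx} with $c_0=c_1/6$.
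\end{proof}

\begin{prop}\label{gain}
For each $K\geq1$ there is $N>0$ with the following property. Let $\sigma_1>0$, and let $S$ be a compact subset of $M\setminus\Sigma$. Then there are $c,C>0$ such that
\begin{equation}\label{gaineq}
|F|_k(z)\leq C\,(K\delta(z))^{-k}
\end{equation}
whenever $k\geq4$, $z\in\W$, $\sigma(z)\geq\sigma_1$, $\delta(z)\leq c/\mu_k$, and one of the following holds.
\begin{itemize}
\item[(a)] A point of $M$ nearest to $z$ lies in $S$.
\item[(b)] For some unit vector $\xi$, we have $H_{\xi\cdot\rho}(z;Y)\geq N\delta(z)|Y|^2$ for all $Y\in\ker\pd\rho(z)$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\delta=\delta(z)$. Let $x\in M$ be a nearest point, so that $|z-x|\leq C\delta$. Put $R=\Lambda\delta$. We will choose $\Lambda$ depending only on $K$, and then $\theta\leq\e_0$ depending on $K,\sigma_1$. After that, $c$ is taken so small that Lemmas~\ref{taylor} and~\ref{chart} apply, $R\leq R_0$, and $R^2\leq\delta$.

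In both cases there is a map $G$ on $\{|t|<c_0R\}$ satisfying \eqref{approx}. In case (a), take the Taylor polynomial of $f\circ\phi_x$ of degree $k-1$. Then \eqref{approx} follows from Lemma~\ref{taylor}, Lemma~\ref{chart}~(i) and the Lipschitz bound of $F$. In case (b), the least eigenvalue of $H_{\xi\cdot\rho}$ on $\ker\pd\rho$ changes by at most $C\delta$ from $z$ to $x$. So \eqref{levi} holds if $N=\Lambda+C$, and Proposition~\ref{reflect} applies.

By Lemma~\ref{chart}~(i), $\tilde G=G\circ A^{-1}$ is a bounded holomorphic map on a ball $B(x,c_2R)$, with $c_2$ fixed. We will show that it is close to $F$ near $z$.

Let $u$ be real with $|u|<c_0R/2$, and let $v\in[0,\infty)^n$ with $|v|=1$. Apply the two-constants theorem to $(G-F\circ A)(u+\zeta v)$ on the upper half-disc of radius $c_0R/2$. For a fixed $c_3>0$ we get
$$
|G-F\circ A|(t)\leq C\e^{1/4},\qquad|t|\leq c_3R,\quad\IM t\in[0,\infty)^n.
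$$
If $\Lambda$ is large, then $|F-\tilde G|\leq C\e^{1/4}$ on a ball of radius comparable to $\delta$ about $z_*=A(i\delta,\dots,i\delta)$. By Lemma~\ref{chart}, $|z_*-x|\leq C\delta$ and $D(\rho(z_*))\geq\delta/C$.

The image of the segment $[z_*,z]$ under $\rho$ is within $C\delta^2$ of the segment $[\rho(z_*),\rho(z)]$. On the latter $D\geq\sigma_1\delta/C$, by concavity. Hence $\W\cap B(x,C\delta)$ contains a neighborhood of $[z_*,z]$ whose radius is comparable to $\sigma_1\delta$. We take $\Lambda$ so large that $B(x,c_2R)$ contains both $B(x,C\delta)$ and $B(z,eK\delta)$. Hadamard's three-circles theorem, applied along a chain of balls from $z_*$ to $z$, now gives
$$
|F-\tilde G|\leq C\e^\kappa\quad\text{on }B(z,\kappa\delta),
$$
where $\kappa>0$ depends only on $\sigma_1$. By \eqref{cauchy},
$$
|F|_k(z)\leq C(K\delta)^{-k}+C\theta^{\kappa k}\Bigl(\frac e{\kappa\delta}\Bigr)^k.
$$
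Choosing $\theta^\kappa\leq\kappa/(eK)$, we obtain \eqref{gaineq}.
\end{proof}

\section{Non-transversal points of proper maps}\label{sec4}

We show in this section that a smooth proper map is holomorphic near each boundary point at which it is not transversal. For a pseudoconvex target, the first lemma reduces to the Hopf lemma of Forn{\ae}ss~\cite{Fo}. Its proof is the continuity principle, written with a holomorphic displacement and a Cauchy integral as in~\cite{Ed}.

\begin{lemma}\label{hopf}
Let $\Omega,\Omega'$ be domains in $\cc^n$ with smooth boundaries, and let $\rho'$ define $\Omega'$. Let $F\colon\Omega\to\Omega'$ be holomorphic, and $\mathcal C^2$ up to the boundary near $p\in\pd\Omega$. Suppose that $p'=F(p)\in\pd\Omega'$ and $d(\rho'\circ F)(p)=0$. Then every holomorphic function on $\Omega'$ extends holomorphically to a neighborhood of $p'$.
\end{lemma}

\begin{proof}
We may assume that $p'=0$ and that $\rho'=\chi-\RE w_n$ on a ball $B(0,4s_0)$. Here $\chi$ is independent of $\RE w_n$ and vanishes to second order at $0$. Let $e_n=(0,\dots,0,1)$. Within the ball,
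\begin{equation}\label{move}
\rho'(w+y)\leq\rho'(w)-\RE y_n+C|y|(|w|+|y|).
\end{equation}
Let $\nu$ be the inner normal at $p$. For small $\eta>0$, the disc $g_0(\zeta)=F(p+\eta(1-\zeta)\nu)$, $|\zeta|\leq1$, lies in $B(0,s_0)$. It lies in $\Omega'$ except for $g_0(1)=0$. By hypothesis, its last component is $O(|1-\zeta|^2)$.

Put $\beta(\zeta)=-(1-\zeta)-N(1-\zeta)^2$ and $g_1=g_0+\e\beta e_n$, where $N\geq2$. Let $|\zeta|=1$ and $r=|1-\zeta|$. If $r\leq1/N$, then $|\beta|\leq2r$ and
$$
\RE\beta=-r^2/2+N(r^2-r^4/2)\geq(N-1)r^2.
$$
By \eqref{move}, $\rho'(g_1)\leq-\e r^2$ on this arc, if $N$ is large and $\e$ is small. The rest of the circle is mapped by $g_0$ into a compact subset of $\Omega'$. So for a fixed small $\e$ we have $\rho'(g_1)\leq-cr^2$ on the whole circle.

For small $t>0$, put $g_2=g_1+y$ with $y=-g_1(1-t)$. Then $|y|\leq Ct$ and $y_n=\e t+O(t^2)$. On the circle, \eqref{move} gives
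$$
\rho'(g_2)\leq-cr^2-\e t+Ct(r+t)\leq-\e t+C't^2<0.
$$
Hence the boundaries of the discs $g_2+se_n$, $0\leq s\leq s_0$, lie in $\Omega'$. For $s=s_0$ the entire disc lies in $\Omega'$, because $g_2-g_0$ is small. Moreover $g_2(1-t)=0$. For $h$ holomorphic on $\Omega'$, the function
$$
\tilde h(w)=\frac1{2\pi i}\int_{|\zeta|=1}\frac{h(g_2(\zeta)+w)}{\zeta-(1-t)}\,d\zeta
$$
is holomorphic near the segment $[0,s_0e_n]$. It equals $h$ near $s_0e_n$. By the identity theorem, it equals $h$ on $\Omega'$ near $0$.
\end{proof}

The passage from an analytic graph to a holomorphic extension in the next proof is classical; compare Bedford--Bell~\cite{BB}.

\begin{prop}\label{nontrans}
Let $F\colon\Omega\to\Omega'$ be a proper holomorphic map between bounded domains in $\cc^n$ with smooth boundaries. Assume that $F\in\mathcal C^\infty(\ov\Omega)$. If $F$ is not transversal at $p\in\pd\Omega$, then $F$ extends holomorphically to a neighborhood of $p$.
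\end{prop}

\begin{proof}
Let $Q_j(w,\lambda)=\prod_{F(z)=w}(\lambda-z_j)$, where the preimages are counted with multiplicity. The coefficients of these monic polynomials are holomorphic on $\Omega'$. By Lemma~\ref{hopf}, they extend across $p'=F(p)$. The equations $Q_j(w,z_j)=0$, $1\leq j\leq n$, define a germ $X$ of an analytic set at $(p,p')$. It has dimension at most $n$ and contains the graph of $F$.

The Taylor series $\hat F$ of $F$ at $p$ is a formal solution of these equations. By Artin's theorem~\cite{Ar}, a formal solution of analytic equations agrees to any prescribed order with a convergent solution. The graph of each convergent solution is an irreducible component of $X$. There are finitely many components, so $\hat F$ converges.

Let $h(z,w)$ be a holomorphic germ which vanishes on the other components of $X$, but not identically on the graph of $\hat F$. Then $h(z,F(z))(F(z)-\hat F(z))=0$ on $\Omega$ near $p$. The first factor has a nonzero Taylor series at $p$. Hence $F=\hat F$ there.
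\end{proof}

\section{Proof of the main results}\label{sec5}

Theorems~\ref{proper} and~\ref{cr} will be derived from the following local result. Where its hypotheses hold at all points, it says that $\Sigma$ is a local maximum set, in the sense studied by S{\l}odkowski~\cite{Sl}.

\begin{thm}\label{local}
Let $M,M'$ be generic submanifolds of $\cc^n$ of class $\E$ and of the same codimension $d$, $1\leq d<n$. Let $f\colon M\to M'$ be a $\mathcal C^3$ map which extends to a wedge at $p$ and is transversal at $p$. Let $\Sigma$ be its $\E$-singular support. Suppose that there is a $\mathcal C^2$ strictly plurisubharmonic function $\psi$ near $p$ such that $\psi\leq\psi(p)$ on $\Sigma$. Then $f$ is of class $\E$ near $p$.
\end{thm}

The proof has three steps. In Step 1 we multiply $|F|_k$ by a weight. In Step 2 we show that the product can be large only at a maximum point to which Proposition~\ref{gain} applies. In Step 3 we return to $M$ by Lemma~\ref{segment}. We keep the notation of section~\ref{sec3}.

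\medskip
\noindent{\bf Step 1. Choice of the weight.}

Subtract $\psi(p)$ and a small multiple of $|z-p|^2$ from $\psi$. Let $U$ be a small ball centered at $p$. For some $\eta>0$, we then have
\begin{gather*}
\psi(p)=0,\qquad H_\psi(z;Y)\geq\eta|Y|^2\ \text{ on }\ov U,\\
\psi\leq0\ \text{ on }\Sigma\cap\ov U,\qquad\psi<-\eta\ \text{ on }\Sigma\cap\pd U.
\end{gather*}
By \eqref{cauchy}, there is $C_2$ such that for $k\geq1$,
\begin{equation}\label{crude}
|F|_k\leq\Bigl(\frac{C_2}{\sigma\delta}\Bigr)^k\quad\text{on }\ov U\cap\W.
\end{equation}
There are $\sigma_0,c_4\in(0,1)$ such that for $x\in M$ near $p$ and small $t>0$,
\begin{equation}\label{ray}
\sigma(x+t\nu)\geq\sigma_0,\qquad c_4t\leq\delta(x+t\nu)\leq t/c_4.
\end{equation}
Put $b=c_4\sigma_0^2/(eK_0)$ and $\sigma_1=b/(eC_2)$. Let $N$ be the constant of Proposition~\ref{gain} for $K=e/b$.

For $h>0$ and $y\in\Gamma$, define
$$
\omega(y)=\sigma(y)^2\,\frac{2h|y|^2}{h^2+|y|^2}.
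$$
With $C_3$ independent of $h$, it satisfies
\begin{equation}\label{omega}
\frac{\omega(y)}{\sigma(y)^2|y|}\leq\min\Bigl(1,\frac{2h}{|y|},\frac{2|y|}h\Bigr),\qquad|\nabla\log\omega(y)|\leq\frac{C_3}{\sigma(y)|y|}.
\end{equation}
Fix $\tau$ so large that
\begin{equation}\label{tau}
C_2e^{-\tau\eta}\leq b,\qquad\tau\eta\sigma_1\geq C_3N.
\end{equation}
None of these constants depends on $k$ or $h$. For $k\geq4$, put
$$
\Phi=\bigl(e^{\tau\psi}\,\omega\circ\rho\bigr)^k\,|F|_k\quad\text{on }\ov U\cap\W.
$$

\medskip
\noindent{\bf Step 2. Estimate at a maximum point.}

We claim that there are $c,C>0$ such that
\begin{equation}\label{claim}
\Phi\leq Cb^k,\qquad k\geq4,\quad0<h\leq c/\mu_k.
\end{equation}
By \eqref{crude} and \eqref{omega},
\begin{equation}\label{apriori}
\Phi^{1/k}\leq C_2\,\sigma\,e^{\tau\psi}\min(1,\,2h/\delta,\,2\delta/h).
\end{equation}
So $\Phi$ tends to $0$ as $\sigma\to0$ or $\delta\to0$, and it attains its maximum at some $z\in\ov U\cap\W$. We may assume that $\Phi(z)>b^k$. Let $C_4=\max_{\ov U}e^{\tau\psi}$. Then \eqref{apriori} and \eqref{tau} give
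$$
\sigma(z)>\frac b{C_2C_4},\qquad\delta(z)<\frac{2C_2C_4}b\,h,\qquad\psi(z)>-\eta.
$$
In particular, we can make $\mu_k\delta(z)$ as small as needed by the choice of $c$.

Suppose first that $\psi(z)\geq1/\tau$ or $z\in\pd U$. Then $z$ lies in the compact set
$$
\bigl(\ov U\cap\{\psi\geq1/\tau\}\bigr)\cup\bigl(\pd U\cap\{\psi\geq-\eta\}\bigr),
$$
which does not meet $\Sigma$. For small $c$, the points of $M$ nearest to $z$ thus lie in a fixed compact subset of $M\setminus\Sigma$. Proposition~\ref{gain}~(a), with $K=C_4/b$, gives
$$
\Phi(z)\leq(C_4\delta(z))^k|F|_k(z)\leq Cb^k.
$$

Suppose now that $z\in U$ and $\psi(z)<1/\tau$. Then \eqref{apriori} gives the better bound $\sigma(z)>\sigma_1$, which does not involve $\tau$. Choose unit vectors $v_0,\dots,v_k$ such that the holomorphic function $g=\langle D^kF(v_1,\dots,v_k),v_0\rangle$ satisfies $|g(z)|=\|D^kF(z)\|\neq0$. Then
$$
\tau\psi+\log\omega\circ\rho+\frac1k\log|g|
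$$
has a local maximum at $z$. Its last term is pluriharmonic near $z$. Put $\xi_0=-\nabla\log\omega(\rho(z))$. On $\ker\pd\rho(z)$, the complex Hessian of $\log\omega\circ\rho$ equals $-H_{\xi_0\cdot\rho}$. Hence
$$
H_{\xi_0\cdot\rho}(z;Y)\geq\tau\eta|Y|^2,\qquad Y\in\ker\pd\rho(z).
$$
So $\xi_0\neq0$, while $|\xi_0|\leq C_3/(\sigma_1\delta(z))$ by \eqref{omega}. By \eqref{tau}, condition (b) of Proposition~\ref{gain} holds with $\xi=\xi_0/|\xi_0|$. Since $K=e/b$, we get
$$
\Phi(z)\leq(e\,\delta(z))^k|F|_k(z)\leq Cb^k.
$$
This proves \eqref{claim}.

\medskip
\noindent{\bf Step 3. Regularity on $M$.}

Let $x\in M$ be so close to $p$, and $t_0$ so small, that the points $z=x+t\nu$, $0<t\leq t_0$, lie in $U$ and satisfy \eqref{ray} and $\psi(z)>-1/\tau$. If $t\leq cc_4/\mu_k$, we may take $h=\delta(z)$ in \eqref{claim}. Then $\omega(\rho(z))\geq\sigma_0^2c_4t$, and
$$
|F|_k(x+t\nu)\leq C\Bigl(\frac{eb}{\sigma_0^2c_4t}\Bigr)^k=C(K_0t)^{-k}.
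$$
This is \eqref{seg2}, and \eqref{seg1} follows from \eqref{crude}. By Lemma~\ref{segment} and the $\mathcal C^3$ bound of $F$, we have $|F|_s(x+t\nu)\leq(B\mu_s)^s$ for all $s\geq1$, uniformly in $x,t$. So the maps $u\mapsto F(\phi(u)+t\nu)$ satisfy uniform $\E$ bounds near $0$. They converge to $f\circ\phi$ as $t\to0$. This completes the proof of Theorem~\ref{local}. \qed

\begin{proof}[Proof of Theorem~\ref{cr}]
Compactness and global minimality give $1\leq d<n$. On a globally minimal generic manifold, continuous CR functions extend holomorphically to a wedge at every point. This is due to Tumanov~\cite{Tu} at minimal points, and to Merker~\cite{Me} and J\"oricke~\cite{Jo} in general. If the boundary value is $\mathcal C^3$, the extension is $\mathcal C^3$ up to the edge on a smaller wedge~\cite[\S7.5]{BER}. Thus the given diffeomorphism $f$ extends to a wedge at each $p\in M$. The image of $F'(p)$ is a complex subspace containing $T_{f(p)}M'$, so it is $\cc^n$. Hence $f$ is transversal.

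Suppose that the compact set $\Sigma$ is not empty. Let $p$ be a point at which $|z|^2$ attains its maximum on $\Sigma$. Theorem~\ref{local} with $\psi=|z|^2$ gives $p\notin\Sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proper}]
Let $f=F|_{\pd\Omega}$. Near each boundary point, $\Omega$ is a wedge to which $f$ extends. We claim that at each boundary point $F$ is transversal or extends holomorphically. For $F\in\mathcal C^\infty(\ov\Omega)$ this is Proposition~\ref{nontrans}. A diffeomorphism of the closures is transversal. If $\Omega'$ is pseudoconvex, it is a domain of holomorphy, and $F$ is transversal by Lemma~\ref{hopf}.

Hence $f$ is transversal at every point of $\Sigma$. Maximizing $|z|^2$ on $\Sigma$ as above shows that $\Sigma$ is empty. Near a transversal point, Proposition~\ref{gain}~(a) and Lemma~\ref{segment} now give $\E$ bounds for $F$ on the segments $x+t\nu$. These fill a one-sided neighborhood of the point. Near the remaining points of $\ov\Omega$ the map is holomorphic. By compactness, $F\in\E(\ov\Omega)$.
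\end{proof}

\section{Local results and examples}\label{sec6}

At a pseudoconvex point of finite type, the boundaries need to be of class $\E$ only locally, and no regularity of the map has to be assumed.

\begin{prop}\label{finitetype}
Let $F\colon\Omega\to\Omega'$ be a proper holomorphic map between bounded pseudoconvex domains in $\cc^n$, $n\geq2$, with smooth boundaries. Let $p\in\pd\Omega$ be of finite D'Angelo type. Assume that $\pd\Omega$ is of class $\E$ near $p$, and that $\pd\Omega'$ is of class $\E$ near a cluster value of $F$ at $p$. Then $F$ is of class $\E$ up to the boundary near $p$.
\end{prop}

\begin{proof}
Catlin's subelliptic estimate~\cite{Ca} and Bell's local extension theorem~\cite{Be} show that $F$ is $\mathcal C^\infty$ up to the boundary near $p$. It is transversal there by Lemma~\ref{hopf}. Catlin~\cite{Ca} also constructs, for a small fixed $r$ and every $N$, a smooth function $\lambda$ such that $|\lambda|\leq1$ and $H_\lambda(z;Y)\geq N|Y|^2$ at all $z\in\pd\Omega\cap\ov B(p,r)$, for all $Y\in\cc^n$.

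Take $Nr^2>4$ and $\psi=\lambda-N|z-p|^2/2$. On $\pd\Omega\cap\pd B(p,r)$ we have $\psi<-1\leq\psi(p)$. If $p\in\Sigma$, then $\psi$ attains its maximum over $\Sigma\cap\ov B(p,r)$ inside the ball. This contradicts Theorem~\ref{local}. The bounds on $\Omega$ follow as in the proof of Theorem~\ref{proper}.
\end{proof}

\begin{exmp}
Theorem~\ref{cr} fails without compactness, even for smooth maps of a minimal real analytic hypersurface. Let $M=\{\IM z_3=|z_1|^2\}\subset\cc^3$. On the closed upper half-plane, put $h(w)=\exp(-(\log(w/i))^2)$. This function is smooth, flat at $0$, and holomorphic near every other point. So
$$
f(z)=(z_1,\,z_2+h(z_3),\,z_3)
$$
is a smooth CR diffeomorphism of $M$. By \eqref{mu} and Taylor's formula, a function of class $\E$ which is flat at $0$ is $O(\exp(-c|x|^{-1/q}))$. The restriction of $h$ to the real axis is not. Hence $\Sigma$ is the complex line $z_1=z_3=0$, for every class $\E$.
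\end{exmp}

\begin{exmp}
The Gevrey index in Theorem~\ref{proper} cannot be lowered. Let $s>1$ and $h(\zeta)=\sum_je^{-j^{1/s}}\zeta^j$. On the closed unit disc, $h$ is of class $G^s$ and of no class $G^{s'}$ with $s'<s$. For small $\e>0$, the map $(z_1+\e h(z_1),z_2,\dots,z_n)$ sends the unit ball biholomorphically onto a domain with $G^s$ boundary.
\end{exmp}

\begin{thebibliography}{99}

\bibitem{Ar} M. Artin, {\it On the solutions of analytic equations}, Invent. Math. {\bf 5} (1968), 277--291.

\bibitem{BER} M.S. Baouendi, P. Ebenfelt and L.P. Rothschild, {\it Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

\bibitem{BJT} M.S. Baouendi, H. Jacobowitz and F. Treves, {\it On the analyticity of CR mappings}, Ann. of Math. (2) {\bf 122} (1985), 365--400.

\bibitem{BR} M.S. Baouendi and L.P. Rothschild, {\it Germs of CR maps between real analytic hypersurfaces}, Invent. Math. {\bf 93} (1988), 481--500.

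\bibitem{BB} E. Bedford and S. Bell, {\it Extension of proper holomorphic mappings past the boundary}, Manuscripta Math. {\bf 50} (1985), 1--10.

\bibitem{Be} S. Bell, {\it Local boundary behavior of proper holomorphic mappings}, Proc. Sympos. Pure Math. {\bf 41}, Amer. Math. Soc., 1984, 1--7.

\bibitem{BC} S. Bell and D. Catlin, {\it Boundary regularity of proper holomorphic mappings}, Duke Math. J. {\bf 49} (1982), 385--396.

\bibitem{BS} H.P. Boas and E.J. Straube, {\it Sobolev estimates for the $\ov\pd$-Neumann operator on domains in $\cc^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. {\bf 206} (1991), 81--88.

\bibitem{Ca} D. Catlin, {\it Subelliptic estimates for the $\ov\pd$-Neumann problem on pseudoconvex domains}, Ann. of Math. (2) {\bf 126} (1987), 131--191.

\bibitem{Ch} M. Christ, {\it The Szeg\H o projection need not preserve global analyticity}, Ann. of Math. (2) {\bf 143} (1996), 301--330.

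\bibitem{DF82} K. Diederich and J.E. Forn{\ae}ss, {\it Boundary regularity of proper holomorphic mappings}, Invent. Math. {\bf 67} (1982), 363--384.

\bibitem{DF88} K. Diederich and J.E. Forn{\ae}ss, {\it Proper holomorphic mappings between real-analytic pseudoconvex domains in $\cc^n$}, Math. Ann. {\bf 282} (1988), 681--700.

\bibitem{Dy} E.M. Dyn'kin, {\it Pseudoanalytic extension of smooth functions. The uniform scale}, Amer. Math. Soc. Transl. (2) {\bf 115} (1980), 33--58.

\bibitem{Ed} A. Edigarian, {\it On the extension of proper holomorphic mappings between domains with real-analytic boundaries}, preprint, arXiv:2612.38749.

\bibitem{Fe} C. Fefferman, {\it The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. {\bf 26} (1974), 1--65.

\bibitem{Fo} J.E. Forn{\ae}ss, {\it Biholomorphic mappings between weakly pseudoconvex domains}, Pacific J. Math. {\bf 74} (1978), 63--65.

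\bibitem{Fu} S. F\"urd\"os, {\it Ultradifferentiable CR manifolds}, J. Geom. Anal. {\bf 30} (2020), 3064--3098; arXiv:1808.02685.

\bibitem{Jo} B. J\"oricke, {\it Deformation of CR-manifolds, minimal points and CR-manifolds with the microlocal analytic extension property}, J. Geom. Anal. {\bf 6} (1996), 555--611.

\bibitem{Ko} J.J. Kohn, {\it Global regularity for $\ov\pd$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. {\bf 181} (1973), 273--292.

\bibitem{La} B. Lamel, {\it A $C^\infty$-regularity theorem for nondegenerate CR mappings}, Monatsh. Math. {\bf 142} (2004), 315--326.

\bibitem{Le} H. Lewy, {\it On the boundary behavior of holomorphic mappings}, Accad. Naz. Lincei {\bf 35} (1977), 1--8.

\bibitem{Me} J. Merker, {\it Global minimality of generic manifolds and holomorphic extendibility of CR functions}, Internat. Math. Res. Notices (1994), no.~8, 329--342.

\bibitem{NWY} L. Nirenberg, S. Webster and P. Yang, {\it Local boundary regularity of holomorphic mappings}, Comm. Pure Appl. Math. {\bf 33} (1980), 305--338.

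\bibitem{Pi} S.I. Pinchuk, {\it On the analytic continuation of holomorphic mappings}, Mat. Sb. {\bf 98(140)} (1975), 416--435.

\bibitem{Ru} W. Rudin, {\it Lectures on the edge-of-the-wedge theorem}, CBMS Regional Conference Series in Mathematics 6, Amer. Math. Soc., 1971.

\bibitem{Sl} Z. S{\l}odkowski, {\it Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. {\bf 115} (1986), 105--130.

\bibitem{Th} V. Thilliez, {\it Functions with ultradifferentiable powers}, arXiv:1909.00177.

\bibitem{Tu} A.E. Tumanov, {\it Extension of CR-functions into a wedge from a manifold of finite type}, Math. USSR-Sb. {\bf 64} (1989), 129--140.

\end{thebibliography}

\end{document}
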